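\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\setlist[enumerate]{label = \textup{(\alph*)}}

\theoremstyle{definition}\newtheorem{Def}{Definition}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}
\newtheorem*{ThNoNum}{Theorem}
\newtheorem{Le}{Lemma}
\newtheorem{Cor}{Corollary}
\newtheorem{Prop}{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\av}[2]{\langle {#1}\rangle_{#2}}
\newcommand{\chr}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}

\title[Two-sided Rubio de Francia inequalities]{Two-sided Rubio de Francia inequalities\\ and the Hare--Klemes conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every fixed $p$, we describe all partitions of the frequency line into intervals for which Rubio de Francia's inequality can be reversed, i.e., for which the Littlewood--Paley theorem holds in $L^p$. This property turns out to improve itself: it cannot hold for an exponent $p>2$ without holding for a larger one. We prove the conjecture of Hare and Klemes (1995) that every rearrangement of lacunary intervals is a Littlewood--Paley partition for all $1<p<\infty$. We also show that the endpoints of a Littlewood--Paley partition form a set of dimension zero, and we find how thick this set can be.
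\end{abstract}
\maketitle

\section{Introduction}

Rubio de Francia's inequality~\cite{Ru1985} of 1985 says that one half of Parseval's identity survives in $L^q$, $2<q<\infty$. However the frequency line is cut into intervals, the $L^q$-norm of the corresponding square function $Sf$ is at most $C_q\|f\|_{L^q}$. The Walsh analog~\cite{Os2017} follows from Gundy's theorem. Borovitskiy, Osipov, and Tselishchev~\cite{BOT} traced the estimates for operators of this kind to two properties, contractivity in $L^2$ and locality, and encoded them in a Bellman-type function. These properties do not depend on the position of the intervals. The other half of Parseval's identity, $\|f\|_{L^q}\le C\|Sf\|_{L^q}$, does: it holds for the dyadic intervals and fails for intervals of equal length. It is a classical problem to decide for which partitions it is true; see~\cite{SS1981,HK1989,La2007}.

Sj\"ogren and Sj\"olin~\cite{SS1981} proved it for lacunary partitions of any finite order and showed that it is equivalent to the corresponding H\"ormander and Marcinkiewicz multiplier theorems. Hare and Klemes related it to the $\Lambda(q)$ property of the endpoints~\cite{HK1989} and found examples of a new kind~\cite{HK1992}. In~\cite{HK1995}, they proved it for intervals placed in an arbitrary order, provided the lengths satisfy $\ell_{n+1}/\ell_n\to\infty$. They conjectured that $\ell_{n+1}/\ell_n\ge\lambda>1$ is enough, and they also took up the question of a necessary and sufficient condition. Lebedev~\cite{Le2014} asked how thick the set of endpoints can be and bounded its box dimension by~$2/q$.

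The closest earlier work is that of Bakas, Ciccone, Di~Plinio, Fraccaroli, Parissis, and Vitturi~\cite{BCDFPV}. They characterize \emph{weak-type} estimates for multipliers with a given singular set by a multiscale Zygmund property. In the scale of Lebesgue spaces, this property is the dual form of the $\Lambda(q)$ condition used below. It is necessary for the two-sided inequality in $L^q$ and, by interpolation, sufficient for it in $L^r$, $2\le r<q$.

In this paper, we show that the multiscale $\Lambda(q)$ condition always implies the same condition with a larger exponent. This closes the gap between $r<q$ and $r=q$ and gives an exact criterion for each exponent. Next, we verify the criterion for all rearrangements of lacunary intervals, which proves the Hare--Klemes conjecture. Finally, we replace Lebedev's bound $2/q$ by zero, with an estimate for the covering numbers whose form cannot be improved. The two implications that are essentially contained in~\cite{BCDFPV} are given short direct proofs, so that paper is not used. One natural question remains open: we do not know whether the two-sided inequality for one exponent $q\ne2$ implies it for all exponents.

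\section{Notation and preliminaries}

We write $e(t)=e^{2\pi it}$ and $\av{u}{I}=|I|^{-1}\int_Iu$. By $M$ we denote the uncentered Hardy--Littlewood maximal operator, defined with closed intervals. For a bounded interval $I$ with center $x_I$, we put
\[
[u]_I^2=\frac1{|I|}\int_\R\frac{|u(x)|^2\,dx}{1+|x-x_I|^2/|I|^2},
\]
so that
\begin{equation}\label{eq:tail}
\av{|u|^2}{I}\le2[u]_I^2\le C\inf_{\overline I}M(|u|^2).
\end{equation}

Throughout, $\Xi\subset\R$ is a non-empty closed set of measure zero. The components $\omega$ of $\R\setminus\Xi$ are called its \emph{gaps}. Let $P_\omega$ be the Fourier multiplier with symbol $\chr_\omega$. For signs $\varepsilon_\omega=\pm1$, we set
\[
T_\varepsilon f=\sum_\omega\varepsilon_\omega P_\omega f,\qquad
Sf=\Big(\sum_\omega|P_\omega f|^2\Big)^{1/2}.
\]

\begin{Def}
Let $1<p<\infty$. We say that $\Xi$ has the property $\LP(p)$ if the operators $T_\varepsilon$ are uniformly bounded in $L^p$.
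\end{Def}

Since $T_\varepsilon^2=\mathrm{id}$, Khinchin's inequality shows that $\LP(p)$ is equivalent to
\[
\|Sf\|_{L^p}\asymp\|f\|_{L^p},\qquad f\in L^2\cap L^p.
\]
The operators $T_\varepsilon$ are unitary and self-adjoint. Hence the exponents for which $\LP(p)$ holds form an interval that contains $2$ and is invariant under $p\mapsto p'$. The property and its constant do not change when $\Xi$ is dilated.

Partitions of $\Z$ into intervals, which give square functions on the circle $\T$, are covered by this definition. Indeed, let $\Xi$ consist of the half-integers that separate the intervals. Then the symbols of $T_\varepsilon$ are the step extensions of the periodic symbols. For $1<p<\infty$, a sequence and its step extension have comparable $L^p$-multiplier norms, by the theorems of de~Leeuw~\cite{dL1965} and Jodeit~\cite{Jo1970}.

For $A\subset\Z$ and $q\ge2$, let $K_q(A)$ be the least constant in the inequality
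\[
\Big\|\sum_{n\in A}a_ne(nt)\Big\|_{L^q[0,1]}\le K_q(A)\,\|a\|_{l^2}
\]
for finitely supported $a$. Thus, $A$ is a $\Lambda(q)$-set if $K_q(A)<\infty$. This constant is monotone, subadditive, and invariant under translations of~$A$.

We need one result on Sidon sets. It is proved in~\cite{Pi1983b}; see also~\cite{Pi1983a}.

\begin{ThNoNum}[G.~Pisier]
Let $\Lambda$ be a set of non-trivial characters of a compact abelian group. Suppose there are $\alpha>0$ and $\rho<1$ such that for every finite $A\subset\Lambda$, the set
\[
\{t:\ \operatorname{Re}\gamma(t)>\rho\ \text{ for all }\gamma\in A\}
\]
has normalized Haar measure at most $2^{-\alpha|A|}$. Then $\Lambda$ is a Sidon set.
\end{ThNoNum}

By Rudin's theorem~\cite{Rud1960}, the $\Lambda(q)$-constants of a Sidon set are $O(\sqrt q)$. Consequently, every $\Lambda\subset\Z\setminus\{0\}$ satisfying Pisier's condition obeys
\begin{equation}\label{eq:pisier}
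K_q(\Lambda)\le C(\alpha,\rho)\sqrt q,\qquad q\ge2.
\end{equation}
To see that the constant depends only on $\alpha$ and $\rho$, place all finite sets of integers that satisfy the condition in different coordinates of the dual group of $\T^{\mathbb N}$. Their union satisfies the same condition, and we apply the two theorems to this union.

\section{Motivating examples}

We begin with two examples showing that the size of $\Xi$ does not decide the matter.

\subsection{Rearranged dyadic intervals}
Let $r_1,r_2,\dots$ be the rational numbers of $(0,1)$, listed in any order, and let $\Xi$ be the closure of the range of the function
\[
x\mapsto\sum_{n:\,r_n<x}2^{-n},\qquad 0\le x\le1.
\]
Its bounded gaps have the lengths $2^{-n}$, exactly as for the dyadic partition of $[0,1]$. But $\Xi$ is a perfect set, so it is not lacunary of any finite order. The ratio of consecutive lengths is $2$, so it lies outside the hypothesis of~\cite{HK1995}. We shall see that it has $\LP(p)$ for all~$p$.

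\subsection{Cubes}
On the other hand, a symmetric Cantor set $\{\sum_k\epsilon_k\ell_k:\epsilon_k\in\{0,1\}\}$ fails $\LP(p)$ for $p\ne2$, however fast $\ell_k$ decreases; see~\cite{SS1981,Le2014}. The obstruction is arithmetic. By a \emph{cube of dimension} $\nu$ we mean a set of integers
\[
\Big\{n_0+\sum_{l=1}^\nu\epsilon_ld_l:\ \epsilon_l\in\{0,1\}\Big\},\qquad d_1\ge1,\quad d_{l+1}\ge4d_l.
\]
The following fact is well known (cf.~\cite{FP1983}).

\begin{Prop}\label{pr:cube}
If $q>2$ and $A\subset\Z$ contains a cube of dimension $\nu$, then $\nu\le C_qK_q(A)^4$.
\end{Prop}
\begin{proof}
The polynomial $F=2^{-\nu/2}e(n_0t)\prod_l(1+e(d_lt))$ has spectrum in $A$, and $\|F\|_{L^2}=1$. Put $\varphi=\sum_l\cos2\pi d_lt$. Since $|F|^2=\prod_l(1+\cos2\pi d_lt)$, Zygmund's inequality for lacunary series gives
\[
\frac\nu2=\int_0^1|F|^2\varphi\le\|F\|_{L^q}^2\|\varphi\|_{L^{(q/2)'}}\le C_qK_q(A)^2\sqrt\nu.\qedhere
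\]
\end{proof}

\section{Main results}

\begin{Def}
For $j\in\Z$, we put $\Xi_j=\{\lfloor2^j\xi\rfloor:\xi\in\Xi\}$. This is the set of integers that we see when we look at $\Xi$ with resolution $2^{-j}$. We define
\[
K_q^*(\Xi)=\sup_{j\in\Z}K_q(\Xi_j).
\]
\end{Def}

Our first theorem is the criterion.

\begin{Th}\label{th:criterion}
Let $2<q<\infty$. The following conditions are equivalent.
\begin{enumerate}
\item $\Xi$ has the property $\LP(q)$.
\item $K_q^*(\Xi)<\infty$.
\item $\Xi$ has the property $\LP(r)$ for some $r>q$.
\end{enumerate}
In particular, the set of all $p$ for which $\Xi$ has $\LP(p)$ is either $\{2\}$ or an open interval.
\end{Th}

For every $q>2$, Bourgain~\cite{Bo1989} constructed a $\Lambda(q)$-set that is not a $\Lambda(r)$-set for any $r>q$. Theorem~\ref{th:criterion} shows that nothing of this kind exists among Littlewood--Paley sets.

Next, we give a sufficient condition that involves only the lengths of the gaps.

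\begin{Th}\label{th:HK}
Suppose that for every $k\in\Z$, at most $N$ gaps of $\Xi$ have length in $[2^k,2^{k+1})$. Then $K_q^*(\Xi)\le C_N\sqrt q$ for all $q\ge2$, and $\Xi$ has $\LP(p)$ for all $1<p<\infty$.
\end{Th}

This settles the conjecture from~\cite{HK1995}, and the condition on the lengths is the best possible.

\begin{Cor}\label{cor:HK}
Let $\ell_1,\ell_2,\dots$ be positive integers, and let $1<p<\infty$, $p\ne2$. The equivalence $\|Sf\|_{L^p(\T)}\asymp\|f\|_{L^p(\T)}$ holds for every partition of $\Z$ into intervals of lengths $\ell_n$, placed in an arbitrary order, if and only if
\begin{equation}\label{eq:lengths}
\sup_k\#\{n:\ 2^k\le\ell_n<2^{k+1}\}<\infty.
\end{equation}
In particular, it holds if $\ell_{n+1}/\ell_n\ge\lambda>1$.
\end{Cor}

Our last theorem concerns thickness. Let $\mathcal N(E,\delta)$ be the least number of intervals of length $\delta$ that cover~$E$.

\begin{Th}\label{th:thick}\leavevmode
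\begin{enumerate}
\item If $\Xi$ has $\LP(p)$ for some $p\ne2$, then there are $c,C>0$ such that
\[
\mathcal N(\Xi\cap I,\delta)\le\exp\big(C\log^{1-c}(|I|/\delta)\big)
\]
for all bounded intervals $I$ and all $0<\delta\le|I|/2$. In particular, $\Xi$ has Hausdorff and Assouad dimension zero.
\item For every $c\in(0,1)$, there is a compact set $\Xi$ that has $\LP(p)$ for all $1<p<\infty$ and satisfies $\mathcal N(\Xi,\delta)\ge\exp\big(\log^{1-c}(1/\delta)\big)$ for all small~$\delta$.
\end{enumerate}
\end{Th}

The proof of part (a) uses only the absence of large cubes. This suggests two conjectures, which we have not been able to prove (the first implies the second):
\begin{itemize}
\item if the cubes in the sets $\Xi_j$ have bounded dimension, then $K_q^*(\Xi)<\infty$ for all $q$;
\item the property $\LP(p)$ for one $p\ne2$ implies it for all $1<p<\infty$.
\end{itemize}

\section{Guessing the criterion}

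This section is only a motivation and is not used in the proofs. Consider a partition of the Walsh frequencies, with the set of endpoints $\Xi$. Cut the frequencies into dyadic blocks of length $2^k$, and write $f=U+V$, where $V$ collects the blocks that meet $\Xi$. The functions $U$ and $V$ are orthogonal on every dyadic interval $J$ of length $2^{-k}$. The operators $T_\varepsilon$ act on $U$ locally, because their symbols are constant on its blocks.

The remaining energies $\av{|V|^2}{J}$ form a non-negative submartingale. They play the role of the Bellman variable $x_2$ in~\cite{BOT}, and for the one-sided inequality their positivity suffices. To reverse the inequality, we have to control $V$ in $L^q(J)$ by this energy. On $J$, the function $V$ is a rescaled Walsh polynomial with spectrum in $\lfloor\Xi/2^k\rfloor$. This leads to condition (b) of Theorem~\ref{th:criterion}.

Now let the spectrum of $f$ lie in $\Xi$ itself. Then $U=0$ for every $k$, so (b) says that $f$ satisfies a reverse H\"older inequality on \emph{all} dyadic intervals. By Gehring's lemma~\cite{Ge1973}, such an inequality improves itself. This leads to condition~(c).

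\section{Proof of Theorem~\ref{th:criterion}}

The implication (c)$\Rightarrow$(a) follows by interpolation with $L^2$. We prove (b)$\Rightarrow$(c) first.

\begin{Le}\label{le:local}
Let $I$ be a bounded interval, and let $F$ be a function in $L^2$ or a finite sum of exponentials. If the spectrum of $F$ lies within the distance $2/|I|$ of $\Xi$, then
\[
\av{|F|^q}{I}^{1/q}\le CK_q^*(\Xi)\,[F]_I.
\]
\end{Le}
\begin{proof}
Dilating $\Xi$ by a power of two does not change $K^*_q(\Xi)$, and translating $F$ does not change its spectrum. So we may assume that $I\subset[0,1]$ and $|I|>1/2$. Fix a Schwartz function $\phi$ with spectrum in $[-1,1]$ such that $|\phi|\ge1$ on $[0,1]$. The function $G=\phi F$ belongs to $L^2$, and its spectrum lies within the distance $5$ of $\Xi$. Therefore,
\[
G(x)=\int_0^1e(\theta x)\sum_{n\in A}\widehat G(n+\theta)\,e(nx)\,d\theta,\qquad A=\Xi_0+\{-5,\dots,5\}.
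\]
(If the spectrum is unbounded, we truncate it and use Fatou's lemma.) By the Minkowski and Cauchy--Schwarz inequalities,
\[
\|G\|_{L^q[0,1]}\le K_q(A)\int_0^1\Big(\sum_n|\widehat G(n+\theta)|^2\Big)^{1/2}d\theta\le11K_q(\Xi_0)\|G\|_{L^2}.
\]
It remains to note that $\|\phi F\|_{L^2}\le C[F]_I$.
\end{proof}

The next lemma is the main point of the proof. Once \eqref{eq:RH} below is available, the argument is Gehring's~\cite{Ge1973}.

\begin{Le}\label{le:gehring}
If $q>2$ and $K=K_q^*(\Xi)<\infty$, then $K_s^*(\Xi)\le2K$ for some $s>q$ that depends only on $q$ and~$K$.
\end{Le}
\begin{proof}
By dilation, it suffices to estimate $K_s(\Xi_0)$. Let $F$ be a trigonometric polynomial with spectrum in $\Xi_0$ and $\|F\|_{L^2[0,1]}=1$. We regard it as a periodic function on $\R$ and put $g=|F|^2$ and $\sigma=q/2>1$. The spectrum of $F$ lies within the distance $1$ of $\Xi$. Hence Lemma~\ref{le:local} applies to every interval with $|I|\le1$, and together with~\eqref{eq:tail} it gives
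\begin{equation}\label{eq:RH}
\av{g^\sigma}{I}^{1/\sigma}\le c^{-1}\inf_IMg,\qquad|I|\le1.
\end{equation}
Here and below, the constants $c$ and $C$ depend only on $q$ and $K$, and all integrals and level sets are taken in $[0,1)$.

Put $\lambda_0=\|g\|_{L^\sigma}\le K^2$. For $\lambda>\lambda_0$, consider the maximal dyadic intervals $I\subset[0,1)$ with $\av{g^\sigma}{I}>\lambda^\sigma$. They cover $\{g>\lambda\}$ and satisfy $\av{g^\sigma}{I}\le2\lambda^\sigma$. By~\eqref{eq:RH}, they lie in $\{Mg>c\lambda\}$. The weak-type estimate for $M$ on periodic functions now yields
\[
\int_{\{g>\lambda\}}g^\sigma\le2\lambda^\sigma\big|\{Mg>c\lambda\}\big|\le C\lambda^{\sigma-1}\int_{\{g>c\lambda/2\}}g.
\]
Let $0<\epsilon\le1$. We multiply by $\epsilon\lambda^{\epsilon-1}$ and integrate over $\lambda>\lambda_0$. Since $\sigma>1$, we obtain
\[
\int g^{\sigma+\epsilon}-\lambda_0^{\sigma+\epsilon}\le C\epsilon\int g^{\sigma+\epsilon}.
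\]
The function $g$ is bounded, so for $C\epsilon\le1/2$ we get $\int g^{\sigma+\epsilon}\le2\lambda_0^{\sigma+\epsilon}$. Thus, $s=q+2\epsilon$ is as required.
\end{proof}

Now we pass from polynomials to multipliers. The following lemma can also be derived from~\cite{BCDFPV}. We prove it by a good-$\lambda$ argument of the type used by Shen~\cite{Sh2005} and by Auscher and Martell~\cite{AM2007}.

\begin{Le}\label{le:mikhlin}
Suppose $s>2$ and $K_s^*(\Xi)<\infty$. Let $m\in C^1(\R\setminus\Xi)$ satisfy
\[
|m(\xi)|+\dist(\xi,\Xi)\,|m'(\xi)|\le1.
\]
Then the multiplier $T$ with symbol $m$ is bounded in $L^r$ for $s'<r<s$, with a norm depending only on $r$, $s$, and $K_s^*(\Xi)$.
\end{Le}
\begin{proof}
By duality, we may assume that $2<r<s$. Let $f\in L^2\cap L^r$. Fix a Lipschitz function $\eta\colon[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. For a bounded interval $I$, we write $Tf=U_I+V_I$, where the two terms are produced by the symbols
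\[
m_I(\xi)=m(\xi)\big(1-\eta(|I|\dist(\xi,\Xi))\big)\quad\text{and}\quad m(\xi)-m_I(\xi),
\]
respectively.

The symbol $m_I$ is bounded and has Lipschitz constant at most $C|I|$ on $\R$. By Plancherel's theorem and the Leibniz rule, the corresponding operator and its adjoint are bounded in $L^2$ with the weight $1+|x-x_I|^2/|I|^2$, uniformly in $I$. By duality, the same is true for the reciprocal weight. The spectrum of $V_I$ lies within the distance $2/|I|$ of $\Xi$, so Lemma~\ref{le:local} applies to it. We arrive at
\begin{equation}\label{eq:UV}
[U_I]_I\le C[f]_I,\qquad\av{|V_I|^s}{I}^{1/s}\le C[V_I]_I\le C\big([Tf]_I+[f]_I\big).
\end{equation}

Put $g=|Tf|^2$ and $h=|f|^2$, and let $L>1>\gamma>0$. For $\lambda>0$, the set $\{Mg>\lambda\}$ is open and has finite measure. Let $I$ be one of its components. We have $Mg\le\lambda$ at the endpoints of $I$. Hence $[Tf]_I^2\le C\lambda$ by~\eqref{eq:tail}, and $Mg=M(g\chr_I)$ on $I\cap\{Mg>L\lambda\}$.

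Suppose $I$ contains a point where $Mh\le\gamma\lambda$. Then \eqref{eq:tail} and~\eqref{eq:UV} give
\[
\av{|U_I|^2}{I}\le C\gamma\lambda\quad\text{and}\quad\av{|V_I|^s}{I}\le C\lambda^{s/2}.
\]
Since $g\le2|U_I|^2+2|V_I|^2$ and $M$ has weak types $(1,1)$ and $(s/2,s/2)$, we obtain
\[
\big|I\cap\{Mg>L\lambda\}\big|\le C\big(\gamma L^{-1}+L^{-s/2}\big)|I|.
\]
All other components lie in $\{Mh>\gamma\lambda\}$. Therefore,
\[
\big|\{Mg>L\lambda\}\big|\le C\big(\gamma L^{-1}+L^{-s/2}\big)\big|\{Mg>\lambda\}\big|+\big|\{Mh>\gamma\lambda\}\big|.
\]
Since $r<s$, we can choose first $L$ and then $\gamma$ so that the coefficient on the right is at most $\frac12L^{-r/2}$. We multiply by $\lambda^{r/2-1}$ and integrate over $0<\lambda<\lambda_1$. The integrals are finite, because $|\{Mg>\lambda\}|\le C\|g\|_{L^1}/\lambda$ and $r>2$. Absorbing the first term on the right and letting $\lambda_1\to\infty$, we get $\|Mg\|_{L^{r/2}}\le C\|Mh\|_{L^{r/2}}\le C\|f\|^2_{L^r}$.
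\end{proof}

Suppose (b) holds. Take $s>q$ from Lemma~\ref{le:gehring}, and let $s'<r<s$. Consider the maximal dyadic intervals $W$ with $\dist(W,\Xi)\ge|W|$. They partition $\R\setminus\Xi$. On the concentric double $2W$ we have $|W|/2\le\dist(\cdot,\Xi)\le5|W|$, so these doubles have bounded overlap.

Let $\psi_W$ be a standard smooth bump that equals $1$ on $W$ and is supported in $2W$, and let $\Psi_W$ be the corresponding multiplier. For any signs, a fixed multiple of $\sum_W\pm\psi_W$ satisfies the hypothesis of Lemma~\ref{le:mikhlin}. We have $P_W=P_W\Psi_W$. The vector-valued M.~Riesz theorem and Khinchin's inequality now give
\[
\Big\|\Big(\sum_W|P_Wf|^2\Big)^{1/2}\Big\|_{L^r}\le C\Big\|\Big(\sum_W|\Psi_Wf|^2\Big)^{1/2}\Big\|_{L^r}\le C\|f\|_{L^r}.
\]
The same holds with $r'$ in place of $r$. Each gap is a union of intervals $W$, and hence
\[
|(T_\varepsilon f,u)|\le\int_\R\sum_W|P_Wf|\,|P_Wu|\le C\|f\|_{L^r}\|u\|_{L^{r'}}.
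\]
Thus, $\Xi$ has $\LP(r)$ for all $s'<r<s$, and (c) is proved.

It remains to prove (a)$\Rightarrow$(b). We start with the known fact that Littlewood--Paley sets are porous (see~\cite{HK1989,Le2014}).

\begin{Le}\label{le:porous}
Suppose $\Xi$ has $\LP(q)$, $q>2$. There is $\kappa>0$, depending only on $q$ and on the $\LP(q)$ constant, such that every bounded interval $I$ contains an open interval of length $\kappa|I|$ that does not meet~$\Xi$.
\end{Le}
\begin{proof}
We may assume that $|I|=1$. Put $\mu=\sup_\omega|\omega\cap I|$, and let $\widehat f=\chr_I$. Then $\|Sf\|_{L^2}=1$ and $\|Sf\|_{L^\infty}^2\le\sum_\omega|\omega\cap I|^2\le\mu$. Consequently,
\[
\|f\|_{L^q}\le C\|Sf\|_{L^q}\le C\mu^{1/2-1/q}.
\]
The left-hand side is a positive constant that depends only on $q$.
\end{proof}

By dilation, it suffices to bound $K_q(\Xi_0)$ in terms of $q$ and the $\LP(q)$ constant. Let $A$ be a finite subset of $\Xi_0$ whose elements have the same parity. For $n\in A$, we choose a point $\xi_n\in\Xi\cap[n,n+1)$ and an interval
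\[
(c_n-\kappa/2,\,c_n+\kappa/2)\subset(\xi_n,\xi_n+1)\setminus\Xi.
\]
Any two of these intervals are separated by one of the points $\xi_n$, so they lie in different gaps.

Fix a Schwartz function $\phi$ with spectrum in $(-\kappa/2,\kappa/2)$ such that $|\phi|\ge1$ on $[0,1]$. For $f(x)=\phi(x)\sum_{n\in A}a_ne(c_nx)$, we have $Sf=|\phi|\,\|a\|_{l^2}$. Hence
\[
\Big\|\sum_{n\in A}a_ne(c_nx)\Big\|_{L^q[0,1]}\le\|f\|_{L^q}\le C\|a\|_{l^2}.
\]
Finally, $|n-c_n|\le2$ and
\[
\sum_{n\in A}a_ne(nx)=\sum_{l\ge0}\frac{(2\pi ix)^l}{l!}\sum_{n\in A}a_n(n-c_n)^le(c_nx).
\]
So $K_q(A)\le e^{4\pi}C$. Adding the estimates for the two parities, we obtain (b).\qed

\section{Proof of Theorem~\ref{th:HK}}

By Theorem~\ref{th:criterion}, we only need to estimate $K_q^*(\Xi)$. The hypothesis is invariant under dilations by powers of two, so it suffices to consider $\Xi_0$. We check that the even elements and the odd elements of $\Xi_0\setminus\{0\}$ form two sets satisfying Pisier's condition, with constants depending only on $N$. Then \eqref{eq:pisier} and subadditivity finish the proof.

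Let $n_1<\dots<n_k$ be non-zero elements of $\Xi_0$ of the same parity. Put $d_i=n_{i+1}-n_i\ge2$, and choose $\xi_i\in\Xi\cap[n_i,n_i+1)$. Then
\[
\tfrac12d_i<\xi_{i+1}-\xi_i<\tfrac32d_i.
\]
Fix $l$ and consider the indices with $2^l\le d_i<2^{l+1}$. The intervals $(\xi_i,\xi_{i+1})$ are disjoint, and their lengths lie between $2^{l-1}$ and $2^{l+2}$. Since $\Xi$ has measure zero, each of them is, up to a null set, a union of gaps shorter than $2^{l+2}$. The total length of all such gaps is at most $2^{l+3}N$. Therefore, there are at most $16N$ such indices.

It follows that the numbers $d_i$ occupy at least $(k-1)/(16N)$ dyadic ranges. Keeping the ranges with $l$ in a suitable residue class modulo $3$, we find a set $D$ of at least $(k-1)/(48N)$ numbers $d_i$ in which consecutive ratios exceed $4$. In particular,
\[
\int_0^1\prod_{d\in D}(1+\cos2\pi dt)\,dt=1.
\]

Let $E$ be the set of $t\in[0,1]$ such that $\cos2\pi n_it>\sqrt3/2$ for all $i$. For $t\in E$, each $n_it$ is within $1/12$ of an integer. Hence each $d_it$ is within $1/6$ of an integer, and $\cos2\pi d_it>1/2$. The product above is non-negative everywhere and is at least $(3/2)^{|D|}$ on $E$. Thus,
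\[
|E|\le(2/3)^{(k-1)/(48N)}.
\]
Since $n_1\ne0$, we also have $|E|\le1/6$, which covers the case $k=1$. We conclude that $|E|\le(2/3)^{k/(96N)}$ for all $k\ge1$. This is Pisier's condition.\qed

\section{Proof of Corollary~\ref{cor:HK}}

Let $\Xi$ be the set of half-integers that separate the intervals of the partition. Its gaps have the lengths $\ell_n$. As noted in Section~2, the periodic inequality is equivalent to $\LP(p)$ for $\Xi$. So \eqref{eq:lengths} is sufficient by Theorem~\ref{th:HK}.

Suppose \eqref{eq:lengths} fails. Then there are pairwise disjoint sets of indices $G_1,G_2,\dots$ such that $|G_m|=m$ and the lengths $\ell_n$, $n\in G_m$, lie in one dyadic range. We arrange the partition so that the intervals of each group are consecutive. Every gap inside the interval formed by the $m$th group occupies at most the fraction $2/m$ of its length. By Lemma~\ref{le:porous} and duality, $\Xi$ does not have $\LP(p)$.\qed

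\section{Proof of Theorem~\ref{th:thick}}

\subsection{The upper bound}
By duality, Theorem~\ref{th:criterion}, and Proposition~\ref{pr:cube}, there is $\nu\ge1$ such that none of the sets $\Xi_j$ contains a cube of dimension $\nu$. We show that a thick set would contain one. The argument is the usual proof of Szemer\'edi's cube lemma, carried out at a suitably chosen resolution.

Let $I$ be a half-open dyadic interval of length $2^{-j_0}$ that meets $\Xi$. For $j\ge0$, we put
\[
B_j=\{\lfloor2^{j_0+j}\xi\rfloor:\ \xi\in\Xi\cap I\}\subset\Xi_{j_0+j},\qquad h(j)=\log_2|B_j|\le j.
\]
We claim that
\begin{equation}\label{eq:entropy}
h(t)\le6\,t^{1-1/(\nu+1)},\qquad t\ge1.
\end{equation}
Any bounded interval is covered by two dyadic intervals of comparable length, so \eqref{eq:entropy} implies part~(a).

Write $h(t)=2\theta t$. We may assume that $0<\theta\le1/2$. Let $J\in\{0,\dots,t\}$ maximize $h(j)-\theta j$. Then $J\ge h(J)\ge\theta t$ and
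\begin{equation}\label{eq:sun}
|B_{J-s}|\le2^{-\theta s}|B_J|,\qquad0\le s\le J.
\end{equation}
We define integers $u_i$ and $s_i$ by
\[
u_0=0,\qquad s_i=\lceil(2u_i+3)/\theta\rceil,\qquad u_{i+1}=u_i+s_i+1.
\]
Since $\theta\le1/2$, we have $u_{i+1}+2\le3(u_i+2)/\theta$. Hence $s_i\le2(3/\theta)^\nu$ for $i<\nu$.

Suppose that $2(3/\theta)^\nu\le\theta t$, so that $s_i\le J$ for $i<\nu$. Starting with $A_0=B_J$, we construct sets $A_i$ and numbers $d_i<2^{u_i}$ such that
\[
|A_i|\ge2^{-u_i}|B_J|,\qquad A_{i+1}=A_i\cap(A_i-d_{i+1}),\qquad d_{i+1}\ge2^{u_i+2}.
\]
Given $A_i$, we divide it into groups according to the value of $\lfloor a/2^{s_i}\rfloor$. By~\eqref{eq:sun}, the number of groups is at most
\[
2^{-2u_i-3}|B_J|\le2^{-u_i-3}|A_i|.
\]
Put $w=2^{u_i+2}$. All but at most $w$ elements of each group have a $w$th successor in the same group, so at least half of the elements of $A_i$ have one. The distance to this successor lies in $[w,2^{s_i})$. Therefore, some distance $d_{i+1}$ occurs at least $2^{-s_i-1}|A_i|$ times. This completes the step.

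The set $A_\nu$ is non-empty, and $d_{i+1}\ge4d_i$. Any point of $A_\nu$, together with $d_1,\dots,d_\nu$, generates a cube of dimension $\nu$ in $B_J$. This is a contradiction. Thus, $\theta^{\nu+1}t<2\cdot3^\nu$, and \eqref{eq:entropy} follows.

\subsection{The examples}
We need two elementary lemmas.

\begin{Le}\label{le:compose}
Let $B\subset\Z$, and let $A_b\subset\{0,\dots,2^s-1\}$ for $b\in B$. Then the set $A=\bigcup_{b\in B}(2^sb+A_b)$ satisfies
\[
K_q(A)\le e^{2\pi}K_q(B)\sup_bK_q(A_b).
\]
\end{Le}
\begin{proof}
Let $F(t)=\sum_be(2^sbt)F_b(t)$, where $F_b$ has spectrum in $A_b$. Let $F_{b,l}$ be obtained from $F_b$ by multiplying its $n$th coefficient by $(n/2^s)^l$. Then
\[
F(z+2^{-s}y)=\sum_{l\ge0}\frac{(2\pi iy)^l}{l!}\sum_be(by)\,e(2^sbz)F_{b,l}(z).
\]
The norm of the left-hand side in $L^q([0,1]^2,dy\,dz)$ equals $\|F\|_{L^q}$. Integrating in $y$ first and then using Minkowski's inequality, we bound the norm of the inner sum on the right by
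\[
K_q(B)\Big\|\Big(\sum_b|F_{b,l}|^2\Big)^{1/2}\Big\|_{L^q}\le K_q(B)\sup_bK_q(A_b)\,\|F\|_{L^2}.\qedhere
\]
\end{proof}

\begin{Le}\label{le:reset}
Let $n,g\ge1$ be integers, let $B\subset\Z$ satisfy $|B|\le2^n$, and put $s=3gn$. There is a map $\tau\colon B\to\{0,\dots,2^s-1\}$ such that the set $A=\{2^sb+\tau(b):b\in B\}$ satisfies $K_{2k}(A)\le\sqrt k$ for $k=1,\dots,g$.
\end{Le}
\begin{proof}
We choose the elements of $A$ one by one, so that a sum of $g$ elements determines its summands up to order. A new element $x$ must avoid the equations
\[
kx+y_1+\dots+y_{g-k}=z_1+\dots+z_g,\qquad1\le k\le g,
\]
where $y_i$ and $z_i$ are elements chosen earlier. These exclude at most $g2^{(2g-1)n}<2^s$ values, so the choice is possible. Sums of $k\le g$ elements then also determine their summands. Expanding $F^k$, we get $\|F\|_{L^{2k}}^{2k}\le k!\,\|F\|_{L^2}^{2k}$ for $F$ with spectrum in $A$.
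\end{proof}

By a \emph{tree} we mean a sequence of non-empty sets $E^{(j)}\subset\{0,\dots,2^j-1\}$, $j\ge0$, with $\lfloor E^{(j+1)}/2\rfloor=E^{(j)}$. We call it \emph{good} if $\sup_jK_q(E^{(j)})<\infty$ for every $q$. We say that it has \emph{exponent} $\alpha$ if $\log_2|E^{(j)}|\ge c_0j^\alpha$ for some $c_0>0$ and all large $j$. A tree with two branches is good and has exponent~$0$.

\begin{Le}\label{le:step}
If there is a good tree with exponent $\alpha\in[0,1)$, then there is a good tree that has every exponent less than $1/(2-\alpha)$.
\end{Le}
\begin{proof}
Let $E^{(j)}$ be the given tree, and put $\beta=1/(1-\alpha)$, so that $\alpha\beta=\beta-1$. Let $j_k=j_0+\lceil k^\beta\rceil$, where $j_0$ is large. For $k\ge1$, we can choose subsets $Q_k\subset E^{(j_k)}$ with $\log_2|Q_k|\asymp k^{\beta-1}$.

We construct sets $A_k\subset\{0,\dots,2^{J_k}-1\}$, starting with $A_0=\{0\}$ and $J_0=0$. Given $A_{k-1}$, we put
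\[
B_k=2^{j_k}A_{k-1}+Q_k,\qquad n_k=\lceil\log_2|B_k|\rceil,\qquad g_k=\lceil\log_2(k+1)\rceil.
\]
Let $A_k$ be the set that Lemma~\ref{le:reset} produces from $B_k$, $n_k$, and $g_k$, and let $J_k=J_{k-1}+j_k+3g_kn_k$. The sets $A^{(j)}=\lfloor A_k/2^{J_k-j}\rfloor$, $j\le J_k$, do not depend on $k$ and form a tree.

This tree is good. Indeed, fix an even integer $q$. For all large $k$, we have $K_q(A_{k-1})\le\sqrt q$. For $j=J_{k-1}+i$ with $0\le i\le j_k$, the set $A^{(j)}$ lies in $2^iA_{k-1}+E^{(i)}$. For $J_{k-1}+j_k\le j\le J_k$, it has exactly one element above each element of $B_k$. Applying Lemma~\ref{le:compose} at most twice, we obtain
\[
K_q(A^{(j)})\le e^{4\pi}\sqrt q\,\sup_iK_q(E^{(i)}),\qquad J_{k-1}\le j\le J_k.
\]
The remaining sets $A^{(j)}$ are finite, and there are finitely many of them.

Finally, $\log_2|A_k|\asymp k^\beta$ and $J_k\le Ck^{\beta+1}\log(k+1)$. Since $|A^{(j)}|$ is non-decreasing, the tree has every exponent less than $\beta/(\beta+1)=1/(2-\alpha)$.
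\end{proof}

The iterates of the map $\alpha\mapsto1/(2-\alpha)$, starting from $0$, are the numbers $d/(d+1)$. So Lemma~\ref{le:step} gives a good tree $A^{(j)}$ with an exponent greater than $1-c$. We put
\[
\Xi=\bigcap_{j\ge0}\ \bigcup_{a\in A^{(j)}}\big[a2^{-j},(a+1)2^{-j}\big].
\]
This set is compact and meets each of these intervals, so $\mathcal N(\Xi,2^{-j})\ge|A^{(j)}|/3$. This gives the required lower bound for all small $\delta$.

Testing the definition of $K_4(A^{(j)})$ on $\sum_{a\in A^{(j)}}e(at)$ near $t=0$, we get $|A^{(j)}|\le C2^{j/2}$. Hence $\Xi$ has measure zero. Finally, $\Xi_j\subset A^{(j)}+\{0,1\}$ for $j\ge0$, and $\Xi_j=\{0\}$ for $j<0$. Thus, $K_q^*(\Xi)<\infty$ for all $q$, and $\Xi$ has $\LP(p)$ for all $1<p<\infty$ by Theorem~\ref{th:criterion}.\qed

\end{document}
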